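\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\St}{\operatorname{St}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GE}{\operatorname{GE}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Avramidi's Free Ideal Conjecture and Linear Quotients of a Word}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be the fundamental group of a closed orientable surface of genus $g\ge1$, and let $K$ be a field. Avramidi conjectured that every ideal of $KG$ with fewer than $2g$ generators is free. Avramidi and Delzant proved this when the number of generators is very small compared with $g$.

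We prove the conjecture in every genus, together with its non-orientable analogue. We also show that a finite 2-complex with fundamental group $G$ and non-positive Euler characteristic is homotopy equivalent to a wedge of the surface and 2-spheres. For any torsion-free one-relator group, we show that ideals are stably free when they have fewer generators than the primitivity rank of the relator, and that this bound is sharp.
\end{abstract}

\section{Introduction}

Let $K$ be a field and $G$ a group. By ideals and modules we mean right ideals and right modules; the involution $g\mapsto g^{-1}$ converts our statements to the other side. The group algebra $KG$ is an \emph{$n$-fir} if every ideal with at most $n$ generators is a free module. We write $\GE_n$ for the subgroup of $\GL_n$ generated by elementary and diagonal matrices.

For a free group $F$, all ideals of $KF$ are free \cite{Coh64,Lew69}, and $\GL_n(KF)=\GE_n(KF)$ for all $n$ \cite{Coh66}. From these facts Bass deduced that finitely generated projective $\Z F$-modules are free \cite{Bas64}.

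Now let $\Sigma$ be a closed surface with $\chi(\Sigma)\le0$, let $G=\pi_1(\Sigma)$, and put $r=2-\chi(\Sigma)$. Thus $r=2g$ if $\Sigma$ is orientable of genus $g$. The augmentation ideal of $KG$ has $r$ generators, and it is not free because $G$ has cohomological dimension two over $K$. In \cite{Avr21}, Avramidi found a division algorithm for orientable surfaces of very high genus, which shows that ideals with two generators are free. Working over $\mathbb{Q}$, he proposed the conjecture that every ideal with fewer than $2g$ generators is free.

The best previous result is due to Avramidi and Delzant \cite{AD23}. They showed that $KG$ is an $n$-fir, and that $\GL_n(KG)=\GE_n(KG)$, if $G$ acts on a $\delta$-hyperbolic space with minimal displacement greater than $100\,\delta\log_2((n+1)!)$. The systole of a hyperbolic surface is $O(\log g)$. For the action on the hyperbolic plane their theorem therefore reaches $n=O(\log g/\log\log g)$, and it does not apply in small genus.

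Our main theorem settles the conjecture.

\begin{theorem}\label{thm:fir}
Let $G$ be the fundamental group of a closed surface $\Sigma$ with $\chi(\Sigma)\le0$, and let $K$ be any field. Every ideal of $KG$ with fewer than $2-\chi(\Sigma)$ generators is free.
\end{theorem}

The proof also controls invertible matrices, which lets us pass to integer coefficients.

\begin{theorem}\label{thm:ge}
With the same notation, let $n\le-\chi(\Sigma)$. Then $\GL_n(KG)=\GE_n(KG)$, and every finitely generated stably free module of rank $n$ over $KG$ or over $\Z G$ is free.
\end{theorem}

\begin{corollary}\label{cor:complex}
A finite connected 2-complex $Y$ with $\pi_1(Y)\cong\pi_1(\Sigma)$ and $\chi(Y)\le0$ is homotopy equivalent to $\Sigma\vee S^2\vee\dots\vee S^2$.
\end{corollary}

In \cite{Avr21,AD23} this conclusion is obtained for presentation complexes with few relators in high genus. Corollary \ref{cor:complex} covers every presentation of positive deficiency, in every genus.

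It is natural to ask what replaces $2g$ for a general one-relator group $G=F/\langle\langle w\rangle\rangle$. The \emph{primitivity rank} $\pi(w)$ is the least rank of a subgroup of $F$ that contains $w$ as an element belonging to no basis \cite{Pud14}. It is $1$ for proper powers and $\infty$ for members of a basis of $F$. Louder and Wilton showed that subgroups of $G$ with fewer than $\pi(w)$ generators are free \cite{LW22}. We prove that ideals have the same threshold.

\begin{theorem}\label{thm:onerel}
Let $G=F/\langle\langle w\rangle\rangle$ with $F$ free of finite rank and $2\le\pi(w)<\infty$, and let $K$ be any field. Every ideal of $KG$ with fewer than $\pi(w)$ generators is stably free. Some ideal with $\pi(w)$ generators is not projective.
\end{theorem}

This falls short of the full analogue of Theorem \ref{thm:fir}: for a general $w$ we do not prove that these ideals are free.

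Our method has some resemblance to the work of Lui and Puder on random graph lifts \cite{LP09}. They study quotient graphs of the cycle spelled by $w$. A quotient has \emph{type A} if the identification that closes up $w$ belongs to a smallest set of identifications generating it. Their key step is to perform the folding in a prescribed order, by a recursion resembling Euclid's algorithm. Each step is reversible, so one can recover how the quotient was produced.

We work with \emph{linear} quotients of the cycle, which appear in \cite{EPS21}. A relation in $KG$ lifts to a map from a free $KF$-module to several copies of the cycle. We fold this map one vertex at a time, stop at the first coincidence, and then remove the copies one by one by reversible steps. The outcome is a linear version of the statement that quotients of small characteristic have type A. Showing that the order of folding does not matter gives Theorem \ref{thm:ge}. No statement of \cite{LP09} is used. The device of stopping at the first coincidence is borrowed from thin position arguments \cite{Gab87}.

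Section \ref{sec:review} collects the background. Section \ref{sec:main} proves Theorems \ref{thm:fir} and \ref{thm:ge} and Corollary \ref{cor:complex}. Section \ref{sec:onerel}, which is independent of it, proves Theorem \ref{thm:onerel}.

\section{Review of Free Group Algebras and of the $w$-Cycle}\label{sec:review}

\subsection{The Rings}

Let $F$ be free on a finite set $X$, and let $1\ne w\in F$ be cyclically reduced and not a proper power. Put $G=F/\langle\langle w\rangle\rangle$, $R=KF$ and $S=KG$. Let $\fa$ be the kernel of $R\to S$. Tensor products are over $R$ unless marked otherwise. We use three known facts.
\begin{enumerate}
\item[(F1)] Submodules of free $R$-modules are free, of well-defined rank \cite{Coh64,Lew69}.
\item[(F2)] $R$ is a domain, its units are the elements $\lambda g$ with $\lambda\in K^*$ and $g\in F$, and $\GL_n(R)=\GE_n(R)$ \cite{Coh66}.
\item[(F3)] $S$ embeds in a division ring $D$ \cite{LL78}.
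\end{enumerate}
By (F1), $\Tor_2^R$ and $\Ext^2_R$ vanish, and the kernel of any map to a free $R$-module is a direct summand. An element of a free module is \emph{primitive} if it belongs to a basis. By (F1), this happens exactly when some homomorphism to $R$ takes it to a unit.

The \emph{nullity} $\nu(\vp)$ of a homomorphism $\vp$ of $R$-modules is the dimension of the kernel of $\vp\otimes D$. We use the same notation for matrices over $S$. Restricting to a direct summand does not increase the nullity.

\subsection{The $w$-Cycle}

The Schreier graph $\Delta$ of $\langle w\rangle$ is a cycle spelling $w$, with trees attached. We call the vertices of the cycle \emph{corners} and its edges \emph{strands}. For a finite-dimensional $K$-vector space $W$ put
\[
M_W=W\otimes_K R/(w-1)R .
\]
As a vector space, $M_W$ is the direct sum of one copy $W_c$ of $W$ for each vertex $c$ of $\Delta$. We identify $W$ with the copy at the base corner. Note that $M_W\otimes S=W\otimes_KS$.

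Let $V$ be the sum of the $W_c$ over all corners. For $u\in X^{\pm1}$, the \emph{star} $\St(u)$ is the set of corners $c$ such that $cu$ is a corner, and $V_u$ is the sum of the $W_c$ with $c\in\St(u)$. Thus $V_u=V\cap Vu^{-1}$. The strands labelled $x$ correspond to $\St(x)$ through their initial vertices, and to $\St(x^{-1})$ through their terminal vertices.

Each corner lies in exactly two stars. The \emph{Whitehead graph} has vertex set $X^{\pm1}$ and one edge for each corner, joining the two stars that contain it.

\subsection{Patches}

The following objects are linear analogues of subgraphs. They are sheaves on a bouquet of circles in the sense of \cite{Fri15}.

\begin{definition}
A \textbf{patch} $\U$ in an $R$-module $E$ consists of a $K$-subspace $U\subseteq E$ and subspaces $U_x\subseteq U\cap Ux^{-1}$ for $x\in X$. We put $U_{x^{-1}}=U_xx$. The module $\langle\U\rangle$ is the cokernel of
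\begin{equation}\label{eq:patch}
\bigoplus_{x\in X}U_x\otimes_KR\longrightarrow U\otimes_KR,\qquad y\otimes1\longmapsto y\otimes x-yx\otimes1 .
\end{equation}
\end{definition}

If $U=U_x=E$ for all $x$, then \eqref{eq:patch} is the standard free resolution of $E$. Hence \eqref{eq:patch} is injective for every patch, and there is a natural map $\langle\U\rangle\to E$. For a finitely presented module, let $\chi$ be the difference of the ranks in a finite free resolution of length one. If $U$ has finite dimension, then
\[
\chi(\langle\U\rangle)=\dim U-\sum_{x\in X}\dim U_x .
\]
The next lemma is a form of the Schreier technique of \cite{Lew69}.

\begin{lemma}\label{lem:tree}
Let $\U$ be a patch in $E$, and define a smaller patch $\U'$ in one of two ways.
\begin{enumerate}
\item Given $\vp:E\to M_W$, let $U'=U\cap\vp^{-1}(V)$ and $U'_x=U_x\cap\vp^{-1}(V_x)$.
\item Given $\Lambda:E\to R$, let $U'=U\cap\ker\Lambda$ and $U'_x=U_x\cap\ker\Lambda$.
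\end{enumerate}
Then $\langle\U'\rangle\to\langle\U\rangle$ is injective with free cokernel.
\end{lemma}

\begin{proof}
For (1), list the vertices $c_1,c_2,\dots$ of $\Delta$ outside the cycle so that each is joined to the cycle and the earlier vertices by at most one edge. Let $V^j=V\oplus W_{c_1}\oplus\dots\oplus W_{c_j}$. Let $\U^j$ consist of the spaces $U\cap\vp^{-1}(V^j)$ and $U_x\cap\vp^{-1}(V^j\cap V^jx^{-1})$.

In the quotient $\U^j/\U^{j-1}$, the vertex space is a subspace $A$ of $W_{c_j}$. At most one edge space $A'$ is non-zero, namely the one belonging to the new edge. Its endpoint map at $c_j$ is an injection $A'\to A$, and its other endpoint map is zero. So the map \eqref{eq:patch} for this quotient is injective with free cokernel. It follows that $\langle\U^{j-1}\rangle\to\langle\U^j\rangle$ is injective with free cokernel, and we take the union over $j$.

For (2), use the same argument with the Cayley tree in place of $\Delta$ and the empty graph in place of the cycle.
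\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

In this section $w$ is the standard relator of $\pi_1(\Sigma)$, a product of commutators or of squares, so $|X|=r\ge2$. Every star consists of two corners. The Whitehead graph is the link of the vertex of $\Sigma$, so it is a cycle of length $2r$.

\begin{definition}
Let $E$ be a free $R$-module of finite rank and let $\vp:E\to M_W$ be onto. A basis $\e_1,\dots,\e_d,\kappa_1,\dots,\kappa_\nu$ of $E$ is \textbf{standard} if the $\vp(\e_i)$ form a basis of $W$ and $\vp(\kappa_j)=0$ for all $j$.
\end{definition}

In that case $\nu=\nu(\vp)$, and the elements $\kappa_j\otimes1$ form a basis of
\[
P(\vp):=\ker(\vp\otimes S).
\]
Two standard bases are \emph{equivalent} if the resulting bases of $P(\vp)$ differ by a matrix in $\GE_\nu(S)$. All our results on surfaces reduce to the following lemma.

\begin{lemma}\label{lem:main}
Let $E$ be a free $R$-module of finite rank, and let $\vp:E\to M_W$ satisfy $\nu(\vp)\le r-2$.
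\begin{enumerate}
\item If $\ker\vp\not\subseteq E\fa$, then $\ker\vp$ contains a primitive element.
\item If $\vp$ is onto, then it has a standard basis, and any two standard bases are equivalent.
\end{enumerate}
\end{lemma}

\subsection{Deducing the Theorems}

Let $A:S^k\to S^m$ be a matrix, $\tilde A$ a lift of it to $R$, and $p_1,\dots,p_d\in R^m$. Let $W$ have basis $e_1,\dots,e_d$. On $E=R^k\oplus R^d$ define
\[
\alpha(a,b)=\tilde Aa+\sum_jp_jb_j\in R^m,\qquad \beta(a,b)=\sum_je_jb_j\in M_W .
\]
The obvious basis of $E$ is standard for $\beta$. We have $P(\beta)=S^k$, and $\alpha\otimes S$ restricts to $A$ on this module. The submodule $E'=\ker\alpha$ is a direct summand, and $\vp=\beta|_{E'}$ satisfies $\nu(\vp)\le\nu(A)$.

If $A$ is onto, we can choose the $p_j$ so that $R^m=\tilde AR^k+\sum_jp_j(w-1)R$. Then $(\alpha,\beta)$ maps $E$ onto $R^m\oplus M_W$. In this case $\vp$ is onto and $P(\vp)=\ker A$.

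\begin{proof}[Proof of Theorem \ref{thm:fir}]
Let $I\ne0$ be generated by the entries of a row $A$ of length $k\le r-1$, with $k$ minimal. Then $\nu(A)=k-1\le r-2$. We show that $A$ is injective.

Suppose $Aa=0$ with $0\ne a\in S^k$. Lifting to $R$ gives a relation
\[
\tilde A\tilde a+\sum_{j=1}^dp_j(w-1)q_j=0 .
\]
Use these $p_j$ in the construction above. The element $(\tilde a,((w-1)q_j)_j)$ lies in $\ker\vp$ and not in $E\fa$. By Lemma \ref{lem:main}(1), there is a primitive element $\kappa$ of $E$ with $\alpha(\kappa)=0$ and $\beta(\kappa)=0$.

The map $E/\kappa R\to M_W$ induced by $\beta$ is onto and has nullity $k-1$. By Lemma \ref{lem:main}(2) it has a standard basis, so $\beta$ has a standard basis containing $\kappa$. Hence $S^k$ has a basis one of whose members is killed by $A$. Then $I$ has $k-1$ generators, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ge}]
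A stably free $S$-module of rank $n\le r-2$ is the kernel of a surjective matrix $A$ of nullity $n$. It equals $P(\vp)$, which is free by Lemma \ref{lem:main}(2).

Next let $A\in\GL_n(S)$, so that $\vp$ is onto with nullity $0$. Take a standard basis of $E'$ for $\vp$. Adjoin elements $\kappa_1,\dots,\kappa_n\in\ker\beta$ which $\alpha$ maps to the coordinate basis of $R^n$. The result is a standard basis for $\beta$, and the $\kappa_j\otimes1$ are the columns of $A^{-1}$. Since $\nu(\beta)=n\le r-2$, it is equivalent to the obvious basis. So $A\in\GE_n(S)$.

For $\Z G$ we use the local-to-global method of Bass \cite{Bas64}, as in \cite{Avr21,AD23}. First note that a submodule of $S^m$ with at most $r-1$ generators is free. Indeed, its projection to one coordinate is free by Theorem \ref{thm:fir} and splits off, and we induct on $m$.

Let $P$ be stably free of rank $n\le r-2$ over $\Z G$. Since $P\otimes_\Z\mathbb{Q}$ is free, there are a free submodule $L\subseteq P$ of rank $n$ and an integer $t\ge1$ with $tP\subseteq L$. Choose them with $t$ minimal, and suppose a prime $p$ divides $t$.

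By the previous observation over $\mathbb{F}_p$, the map $L/pL\to P/pP$ has free image. Its kernel is then a direct summand, so it is free as well. Thus $L/pL$ has a basis whose first $s$ members generate the kernel. As $\GL_n=\GE_n$ over $\mathbb{F}_pG$, after rescaling by units this basis is obtained from a basis of $L$ by elementary operations. So it lifts to a basis $b_1,\dots,b_n$ of $L$. The module $\{y\in P:py\in L\}$ is then free on $b_1/p,\dots,b_s/p,b_{s+1},\dots,b_n$. It contains $(t/p)P$, contradicting minimality. Hence $P=L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complex}]
By Schanuel's lemma, $\pi_2(Y)$ is stably free of rank $\chi(Y)-\chi(\Sigma)\le-\chi(\Sigma)$. So it is free. Choose a map $\Sigma\to Y$ inducing an isomorphism on $\pi_1$, and extend it over one 2-sphere for each member of a basis of $\pi_2(Y)$. The result induces an isomorphism on the homology of the universal covers, so it is a homotopy equivalence.
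\end{proof}

\subsection{Removing the Cycles Recursively}

We turn to Lemma \ref{lem:main}. Fix $\vp:E\to M_W$ with $\nu(\vp)\le r-2$, and let $d=\dim W$.

\begin{definition}
A non-zero $\e\in E$ is \textbf{special} if $\vp(\e)\in W_c$ for some corner $c$. The corresponding vector $e\in W$, which may be zero, is its \textbf{value}. A finite-dimensional patch $\U$ in $E$ is \textbf{admissible} if $\langle\U\rangle$ maps isomorphically onto a direct summand of $E$, and there is no $y\in U_x$, for any $x\in X$, with both $y$ and $yx$ special.
\end{definition}

For $\theta\in W^*$, we write $\theta\vp$ for the composite $E\to M_W\to R/(w-1)R$.

\begin{lemma}\label{lem:peel}
Let $\U$ be admissible. Every special element of $U$ is primitive. For special $\e,\e'\in U$ with values $e,e'$, at least one of the following holds.
\begin{enumerate}
\item[(a)] $\e'\in K\e$.
\item[(b)] $\e$ and $\e'$ are two members of one basis of $E$, and the non-zero vectors among $e,e'$ are linearly independent.
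\item[(c)] There are $\theta\in W^*$ and a lift $\Lambda:E\to R$ of $\theta\vp$ such that $\theta(e),\theta(e')\ne0$ and $\Lambda(\e),\Lambda(\e')$ are units.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct subspaces $W=W^d\supset W^{d-1}\supset\cdots$ with $\dim W^i=i$, and admissible patches $\U^d\supseteq\U^{d-1}\supseteq\cdots$, with the following properties:
\begin{itemize}
\item $\vp(U^i)\subseteq V\cap M_{W^i}$ and $\vp(U^i_x)\subseteq V_x$;
\item $U^i$ contains every special element of $U$ whose value lies in $W^i$.
\end{itemize}
We identify $E^i=\langle\U^i\rangle$ with a direct summand of $E$. The patch $\U^d$ is given by Lemma \ref{lem:tree}(1). We stop when $i=0$ or when $U^i$ has no special element.

Suppose $i\ge1$ and $\e\in U^i$ is special, say with $\vp(\e)\in W_{c_0}$. Put $N_u=\vp(U^i_u)$. By admissibility, $\vp$ is injective on $U^i_u$, and $N_u$ meets each of the two summands of $V_u$ trivially.

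\emph{We claim that the projection of some $N_x$ to some corner of $\St(x)$ is a proper subspace of $W^i$.} Otherwise each $N_u$ is the graph of an isomorphism between two copies of $W^i$. Walk along the Whitehead cycle from $c_0$. This lists the corners as $c_0,\dots,c_{2r-1}$, with $\St(u_j)=\{c_{j-1},c_j\}$ for $1\le j\le2r-1$. The sum $W_{c_0}+N_{u_1}+\dots+N_{u_{2r-1}}$ is direct, because a non-zero element of $N_{u_j}$ has a non-zero component at $c_j$. So the sum $K\e+U^i_{u_1}+\dots+U^i_{u_{2r-1}}$ is direct too, and
\[
\operatorname{rank}E^i=\dim U^i-ri\ \ge\ (2r-1)i+1-ri=(r-1)i+1 .
\]
Since $\vp(E^i)\subseteq M_{W^i}$, we get $\nu(\vp)\ge(r-2)i+1\ge r-1$. This contradiction proves the claim.

So there are a strand $s$, labelled $x$, and a non-zero functional $\theta_i$ on $W^i$ that kills the component of $N_x$ along $s$. Delete $s$ from the cycle and lift the remaining path to the Cayley tree. This assigns distinct elements $g_c\in F$ to the corners. Define
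\[
\Lambda_i(y)=\sum_c\theta_i(\vp(y)_c)\,g_c\qquad(y\in U^i).
\]
By the choice of $\theta_i$, we have $\Lambda_i(yx')=\Lambda_i(y)x'$ for every $x'\in X$ and $y\in U^i_{x'}$. So $\Lambda_i$ extends to a homomorphism $E^i\to R$, which lifts $\theta_i\vp$. Let $W^{i-1}=\ker\theta_i$, and let $\U^{i-1}$ be the patch given by Lemma \ref{lem:tree}(2) for $\Lambda_i$. The required properties hold because the $g_c$ are distinct. This completes the construction.

Define the \emph{level} of a special element of $U$ to be the least $i$ such that $W^i$ contains its value. If $\e$ has level $i\ge1$, then $\Lambda_i(\e)=\theta_i(e)g_c$ is a unit, so $\e$ is primitive. If it has level $0$, then $\e\in U^0$. Here $\vp(U^0)=0$, so all $U^0_x$ vanish by admissibility, and $E^0=U^0\otimes_KR$. Again $\e$ is primitive.

If $\e$ and $\e'$ both have level $0$, then (a) or (b) holds. If $\e$ has level $i$ and $\e'$ has smaller level, then $E^i=\e R\oplus\ker\Lambda_i$ and $\e'$ is primitive in $\ker\Lambda_i$, so (b) holds. If both have level $i\ge1$, extend $\theta_i$ to $\theta\in W^*$. Since $E^i$ has a free complement, $\Lambda_i$ extends to a lift of $\theta\vp$, and (c) holds.
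\end{proof}

\subsection{Stopping at the First Coincidence}

Let $B$ be a basis of $E$. The elements $bg$, with $b\in B$ and $g\in F$, form a $K$-basis of $E$. A \emph{forest} over $B$ is a finite set $T$ of such elements which, together with $bg$, contains $bg'$ for every prefix $g'$ of the reduced word $g$. It defines a patch $\U(T)$, with $U$ the span of $T$ and $U_x=U\cap Ux^{-1}$. The module $\langle\U(T)\rangle$ is free on $B\cap T$.

Call $T$ \emph{clean} if its span has no special element. Call $T$ \emph{critical} if it is not clean but is obtained from a clean forest by adding one element $t$.

If $T$ is critical, then $\U(T)$ is admissible. Indeed, $t$ meets at most one edge of $T$. So for $y\in U_x$ it occurs in at most one of $y$ and $yx$, and the other lies in the span of a clean forest.

If $E$ has a special element, then adding elements one at a time to any clean forest, in an order that exhausts the $K$-basis, eventually gives a critical one. By Lemma \ref{lem:peel}, $E$ then has a primitive special element.

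Let $\e$ be primitive and special, with value $e$. Then $\vp(\e R)=M_{Ke}$, and $\vp$ induces
\[
\vp_\e:E/\e R\to M_{W/Ke},\qquad \nu(\vp_\e)\le\nu(\vp).
\]
We argue by induction on the rank of $E$.

\begin{proof}[Proof of Lemma \ref{lem:main}(1)]
Let $z\in\ker\vp$ with $z\notin E\fa$. As $z$ is special, there is a primitive special element $\e$, with $\vp(\e)=eg$ for some $g\in F$. If $e=0$ we are done.

Otherwise $z\notin\e R+E\fa$. For if $z\in\e a+E\fa$, then applying $\vp\otimes S$ shows that $a\in\fa$, whence $z\in E\fa$. By induction, $\ker\vp_\e$ contains a primitive element. Lift it to $E$ and subtract an element of $\e R$ to make its image zero.
\end{proof}

\begin{proof}[Existence in Lemma \ref{lem:main}(2)]
If $\vp$ is onto and $E\ne0$, there is a special element, and hence a primitive one. Let $\e$ be any primitive special element, with $\vp(\e)=eg$. By induction, $\vp_\e$ has a standard basis. Lift it to $E$, and correct the lifts by elements of $\e R$ so that their images lie in $W$ or vanish, as required. Together with $\e g^{-1}$ they form a standard basis.
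\end{proof}

\subsection{Independence of the Order of Folding}

It remains to prove that any two standard bases are equivalent. We assume that $\vp$ is onto, that $E\ne0$, and that the statement holds in smaller rank.

Let $\e$ be primitive and special, with value $e$. We have just seen that some standard basis contains a unit multiple of $\e$. All such bases are equivalent. If $e\ne0$, this follows by induction from the isomorphism $P(\vp)\cong P(\vp_\e)$. If $e=0$, then $P(\vp_\e)=P(\vp)/\e S$, and by induction the transition matrix is block triangular, with diagonal blocks a unit and a matrix in $\GE_{\nu-1}(S)$. We denote this equivalence class by $[\e]$.

\medskip
\emph{Step 1: special elements $\e,\e'$ of one admissible patch satisfy $[\e]=[\e']$.} We use the three cases of Lemma \ref{lem:peel}. Case (a) is clear.

In case (b), the image of $\e'$ is primitive and special for $\vp_\e$. So a unit multiple of it lies in a standard basis for $\vp_\e$. By the condition on $e$ and $e'$, this basis lifts to a standard basis containing unit multiples of both $\e$ and $\e'$.

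In case (c), we have $E=\e R\oplus\ker\Lambda=\e'R\oplus\ker\Lambda$. The map $\vp$ takes $\ker\Lambda$ into $M_{\ker\theta}$. It takes it onto this module, because $M_W=M_{Ke}\oplus M_{\ker\theta}$. A standard basis of $\ker\Lambda$ can be completed by a unit multiple of either $\e$ or $\e'$, and the two completions give the same basis of $P(\vp)$.

Thus each admissible patch with a special element has a well-defined class. In particular, so does each critical forest.

\medskip
\emph{Step 2: all critical forests over a fixed basis $B$ have the same class.} It suffices to compare the critical subforests of one forest $T_\infty$ that is not clean. By downward induction on the size of a clean forest $T\subseteq T_\infty$, we show that all its one-element extensions in $T_\infty$ have the same class, and we assign this class to $T$. Every critical subforest then has the class of the empty forest.

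Let $T_1=T\cup\{t_1\}$ and $T_2=T\cup\{t_2\}$ be two such extensions, and let $T_{12}=T_1\cup T_2$. If $T_1$ is clean, then $T_{12}$ has the class of $T_1$. It also has the class of $T_2$: by induction if $T_2$ is clean, and by Step 1 if $T_2$ is critical. The case where $T_2$ is clean is symmetric.

Now suppose $T_1$ and $T_2$ are both critical. If $\U(T_{12})$ is admissible, Step 1 applies. Otherwise some $y$ and $yx$ in the span of $T_{12}$ are both special. Neither lies in the span of $T$, and each $t_i$ occurs in at most one of them. So one lies in the span of $T_1$ and the other in the span of $T_2$. As $[y]=[yx]$, the two classes agree.

We write $[B]$ for the common class of the critical forests over $B$.

\medskip
\emph{Step 3: $[B]$ does not depend on $B$.} By (F2), any two bases are connected by moves of the forms
\[
b\mapsto\lambda b,\qquad b\mapsto b+\lambda b',\qquad b\mapsto bu,
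\]
where $\lambda\in K^*$, $u\in X^{\pm1}$, and $b\ne b'$ are basis elements. The first move does not change the span of any forest.

For the second move, grow a forest one element at a time, always adding $b'g$ before $bg$. Its span is the same over both bases at every stage. So we reach the same critical patch over both.

For the third move, consider $T=\{b,bu\}$. The forests containing $T$ are the same over both bases, so if $T$ is clean we reach a common critical forest. If $b$ and $bu$ are both special, the two classes are $[b]$ and $[bu]$, which are equal. In the remaining case $\U(T)$ is admissible and contains a critical forest over each basis, so Step 1 applies.

\medskip
Finally, let $B$ be a standard basis and $b\in B$. The forest $\{b\}$ is critical, so $[B]=[b]$, which is the equivalence class of $B$. By Step 3, all standard bases are equivalent. This proves Lemma \ref{lem:main}, and with it Theorems \ref{thm:fir} and \ref{thm:ge} and Corollary \ref{cor:complex}.

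\section{Arbitrary One-Relator Groups}\label{sec:onerel}

We return to a general $w$ with $2\le\pi(w)<\infty$. Theorem \ref{thm:onerel} reduces to the following linear analogue of the dependence theorem of \cite{LW22}.

\begin{proposition}\label{prop:dep}
Let $N\subseteq M_W$ be a submodule with $N\cap W=0$. If $N$ is not free, then the inclusion $N\to M_W$ has nullity at least $\pi(w)-2$.
\end{proposition}

The proof will show that $\chi(N)\ge\dim W+\pi(w)-2$ after a normalization. The closest earlier result is the polymatroid theorem of Shomroni \cite{Sho26}, which gives the lower bound $\dim W$ in this setting. We use three further known facts.
\begin{enumerate}
\item[(F4)] If $w$ involves every letter and has minimal length in its $\operatorname{Aut}(F)$-orbit, then its Whitehead graph is connected and has no cut vertex \cite{Whi36}.
\item[(F5)] The vertices of a finite connected graph with no cut vertex can be ordered so that each one, except the first and the last, has both an earlier and a later neighbour \cite{LEC67}.
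\item[(F6)] If $w$ is not a proper power, it has a \emph{stacking}: a total order on the corners for which each bijection $\St(x)\to\St(x^{-1})$, $c\mapsto cx$, is increasing \cite{LW17}.
\end{enumerate}

\subsection{Deducing Theorem \ref{thm:onerel}}

Let $I\ne0$ be generated by $f_1,\dots,f_k$ with $k<\pi(w)$, and choose lifts $\tilde f_i\in R$. For a finite set $\Pi\subset R$ put
\[
J=\sum_i\tilde f_iR+\sum_{p\in\Pi}p(w-1)R,\qquad Q=R/J .
\]
The ideal $J$ is free of finite rank. Let $W\subseteq Q$ be the span of the image of $\Pi$. It is fixed pointwise by $w$, so there is a natural map $M_W\to Q$. Let $N$ be its kernel and $Q'$ its image. Note that $N\cap W=0$.

The rule $p\mapsto p(w-1)$ gives a well-defined map
\[
\partial:W\otimes_KS\to J\otimes S,
\]
since $J(w-1)\subseteq J\fa$. Let $I_\Pi$ be its cokernel. There are surjections $S^k\to I_\Pi\to I$. The kernels $L_\Pi$ of the maps $S^k\to I_\Pi$ increase with $\Pi$, and their union is the kernel of $S^k\to I$.

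We claim that $I_\Pi$ is stably free. This is clear if $L_\Pi=0$. Otherwise $I_\Pi\otimes_SD$ has dimension at most $k-1$, so the kernel of $I_\Pi\otimes_SD\to D$ has dimension at most $k-2$.

Compare the resolutions $W\otimes_KR\xrightarrow{w-1}W\otimes_KR$ of $M_W$ and $J\to R$ of $Q$. The map $M_W\to Q$ lifts to a chain map whose degree one part induces $\partial$. So the kernel just described is the cokernel of $\Tor_1(M_W,D)\to\Tor_1(Q,D)$. As $\Tor_2$ vanishes, it contains the cokernel of $\Tor_1(M_W,D)\to\Tor_1(Q',D)$. By the long exact sequence, the latter is the kernel of $N\otimes D\to M_W\otimes D$. Hence $N\to M_W$ has nullity at most $k-2<\pi(w)-2$, and $N$ is free by Proposition \ref{prop:dep}.

It follows that both maps in
\[
\Ext^1_R(Q,S)\to\Ext^1_R(Q',S)\to\Ext^1_R(M_W,S)=\Hom_S(W\otimes_KS,S)
\]
are onto. So the dual of $\partial$ is onto, and $\partial$ is a split injection. This proves the claim.

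The $L_\Pi$ are therefore direct summands of $S^k$. A strict inclusion between two of them increases the dimension over $D$, so they stabilize. Thus $I=I_\Pi$ for some $\Pi$, and $I$ is stably free.

For sharpness, $G$ has a non-free subgroup $H$ with $\pi(w)$ generators \cite{LW22}. The elements $h-1$, for $h$ among these generators, generate an ideal of $KG$. As a $KH$-module, this ideal has the augmentation ideal of $KH$ as a direct summand. If it were projective, $H$ would have cohomological dimension at most one over $K$. Being torsion-free, $H$ would then be free \cite{Dun79}. This completes the deduction.

\subsection{Choosing a Model}

We begin the proof of Proposition \ref{prop:dep}. By Lemma \ref{lem:tree}(1), $N$ is the direct sum of a free module and a finitely presented one. Splitting off further free summands, we may assume that $N\ne0$ is finitely presented and that $\Hom_R(N,R)=0$. We may also assume that $N$ lies in no $M_{W'}$ with $W'\subsetneq W$. Let $d=\dim W$. Since $\dim_D(N\otimes D)\ge\chi(N)$, it suffices to prove that
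\begin{equation}\label{eq:goal}
\chi(N)\ge d+\pi(w)-2 .
\end{equation}

\begin{definition}
A \textbf{system} $\N$ is a family of subspaces $N_x\subseteq V_x$, for $x\in X$. Put $N_{x^{-1}}=N_xx$ and $N_*=\sum_{u\in X^{\pm1}}N_u$. We regard $\N$ as a patch with vertex space $N_*$, and write $\chi(\N)=\dim N_*-\sum_{x\in X}\dim N_x$. The system is
\begin{itemize}
\item \textbf{saturated} if $N_*\cap V_u=N_u$ for all $u$;
\item \textbf{leafless} if $N_u\subseteq\sum_{u'\ne u}N_{u'}$ for all $u$;
\item \textbf{efficient} if $N_u\cap W_c=0$ for all $u$ and $c\in\St(u)$;
\item \textbf{full} if $N_u$ projects onto $W_c$ for all $u$ and $c\in\St(u)$;
\item \textbf{connected} if there is no $x$ and no partition of $\St(x)$ into two non-empty parts such that $N_x$ is the sum of its subspaces supported on the two parts.
\end{itemize}
\end{definition}

Say that a patch $\U$ in $M_W$ \emph{presents} $N$ if $\langle\U\rangle$ maps isomorphically onto $N$. In that case $U=\sum_uU_u$. Otherwise a non-zero functional on $U$ killing all the $U_u$ would give a non-zero map $N\to R$.

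By Lemma \ref{lem:tree}(1), the patch with spaces $N\cap V$ and $N\cap V_x$ presents $N$. It is therefore a saturated system, which we call $\N^+$. Let $\N^-\subseteq\N^+$ be a minimal system presenting $N$. Both systems are efficient, since $N\cap W=0$.

The system $\N^-$ is leafless. Otherwise there is a functional $f$ on $N^-_*$ that kills every $N^-_{u'}$ with $u'\ne u$, but not $N^-_u$. Replace $N^-_*$ by $\ker f$ and $N^-_u$ by $N^-_u\cap\ker f$. For the quotient of the two patches, \eqref{eq:patch} is an isomorphism $R\to R$. So the smaller patch also presents $N$, contradicting minimality.

The system $\N^-$ is also full. Since it is leafless, the two stars containing a corner have the same projection to that corner. So the projections to all corners are a single subspace $W'\subseteq W$. Then $N\subseteq M_{W'}$, and $W'=W$.

\medskip
We now vary the free group. A \emph{model} consists of a free group $F'$ with a finite basis, a cyclically reduced $w'\in F'$, a homomorphism $\psi:F'\to F$ with $\psi(w')=w$, and a submodule $N'\subseteq M'_W$ such that $N'\otimes_{R'}R$ maps isomorphically onto $N$. Here $R'$ and $M'_W$ are formed from $F'$ and $w'$.

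In any model $w'$ is not a proper power, and $N'$ inherits our assumptions on $N$. In particular it has no free summand, so it is presented by systems as above. Moreover $\chi(N')=\chi(N)$, because
\[
\Tor_1^{R'}(N',R)\subseteq\Tor_1^{R'}(M'_W,R)=0 .
\]
We will use the following remark. If $L\to M'_W$ is any map of $R'$-modules such that $L\otimes_{R'}R$ maps isomorphically onto $N$, then the image of $L$ is a model.

Choose a model with $|w'|$ minimal and, subject to this, with the number $r$ of letters occurring in $w'$ maximal. The systems $\N^\pm$ of $N'$ involve only these letters, so by the remark we may discard the others. This model has three properties.
\begin{enumerate}
\item \emph{Its Whitehead graph is connected and has no cut vertex.} This follows from (F4).
\item \emph{Both $\N^+$ and $\N^-$ are connected.} Suppose $N_x$ splits along a partition of the strands labelled $x$. Relabel the two parts by two new letters, both mapping to $x$. The same subspaces form a system for the new word, and the module it defines induces up to $N'$. By the remark we get a model of the same length with $r+1$ letters, a contradiction.
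\item \emph{$r\ge\pi(w)$.} Otherwise $w$ belongs to a basis of $\psi(F')$, a group of rank at most $r$. By the remark there is then a model $N''$ whose word is a single letter. There $V=W$, so $N''\cap V=0$, and $N''$ is free by Lemma \ref{lem:tree}(1). This is impossible.
\end{enumerate}

We drop the primes. To prove \eqref{eq:goal}, it now suffices to show that $\chi(\N^\pm)\ge d+r-2$. This is a statement of linear algebra, and all the properties in the definition of a system survive field extension. So we may assume that $K$ is infinite.

\subsection{A Generic Hyperplane}

Fix a stacking. Let $\N$ be a system and $s$ a strand labelled $x$, with initial corner $c$. Consider the elements of $N_x$ supported on corners $\le c$, and let $\operatorname{gr}_s\N\subseteq W$ be the space of their components at $c$. Using $N_{x^{-1}}$ and the terminal corner gives the same space. Put $h(s)=\dim\operatorname{gr}_s\N$. The sum of $h(s)$ over the strands labelled $x$ is $\dim N_x$.

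\begin{lemma}\label{lem:generic}
Let $\N$ be saturated, efficient and connected. Suppose that, among the strands with some fixed label, at least as many have $h=d$ as have $h=0$. Then $\chi(\N)\ge d+r-2$.
\end{lemma}

The proof cuts $\N$ by a generic hyperplane, as in the Dilworth truncation of matroid theory \cite{Lov77}.

\begin{proof}
For $\eta=(\eta_c)$ in the annihilator $N_x^\perp\subseteq V_x^*$, let
\[
N_x^\eta=\{n\in N_x:\eta_c(n_c)=0\text{ for all }c\}.
\]
The following conditions hold on a non-empty Zariski open subset of $N_x^\perp$.
\begin{enumerate}
\item[(i)] The function $h$ computed for $N_x^\eta$ takes its generic values, which we denote by $h_1(s)$.
\item[(ii)] If $h(s)\ge1$, then the component of $\eta$ along $s$ is non-zero on $\operatorname{gr}_s\N$.
\item[(iii)] For no non-empty proper subset $A\subset\St(x)$ does the part of $\eta$ supported on $A$ annihilate $N_x$.
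\end{enumerate}
Condition (i) holds by semicontinuity. Condition (ii) holds because efficiency makes each projection $N_x^\perp\to W_c^*$ onto. Condition (iii) holds because $\N$ is connected.

By saturation, the restriction $N_*^\perp\to N_u^\perp$ is onto for each $u$. So we may choose $H\in N_*^\perp$ all of whose $2r$ restrictions satisfy (i)--(iii). Let $\rho$ send $n\in V$ to the vector $(H_c(n_c))_c$ of scalars. Put $C_u=\rho(N_u)$ and $C_*=\rho(N_*)=\sum_uC_u$. By (i), for $u=x^{\pm1}$,
\begin{equation}\label{eq:dimC}
\dim C_u=\dim N_x-\sum_{s\text{ labelled }x}h_1(s).
\end{equation}
We estimate the image and the kernel of $\rho$ on $N_*$ separately.

\emph{The image.} Order the vertices of the Whitehead graph as in (F5). Split $\St(u)$ into the set $A_u$ of corners joining $u$ to earlier vertices and the set $B_u$ of corners joining it to later ones. Let $a_u$ and $b_u$ be the dimensions of the projections of $C_u$ to these sets. If $u'$ is earlier than $u$, then $C_{u'}$ vanishes on $B_u$. By triangularity, $\dim C_*\ge\sum_ub_u$. In the same way $\dim C_*\ge\sum_ua_u$.

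We always have $a_u+b_u\ge\dim C_u$. Equality means that $C_u$ is the direct sum of the two projections. The coordinates of each element of $C_u$ sum to zero, so in that case the part of $H$ supported on $A_u$ annihilates $N_u$. By (iii), the inequality is strict for all $u$ except the first and the last. Adding the two bounds gives
\begin{equation}\label{eq:image}
\dim C_*\ge\sum_{x\in X}\dim C_x+r-1 .
\end{equation}

\emph{The kernel.} Filter $N_*\cap\ker\rho$ by the order on the corners. If $s_c$ and $s'_c$ are the two strands at $c$, then the graded piece at $c$ has dimension at least $\max(h_1(s_c),h_1(s'_c))$. Going once around the cycle, we obtain
\begin{align}
\dim(N_*\cap\ker\rho)&\ge\sum_sh_1(s)+\frac12\sum_c|h_1(s_c)-h_1(s'_c)|\notag\\
&\ge\sum_sh_1(s)+\max h_1-\min h_1 .\label{eq:kernel}
\end{align}
By efficiency, $h$ vanishes on the lowest strand with any given label. So $\min h_1=0$. Now \eqref{eq:dimC}, \eqref{eq:image} and \eqref{eq:kernel} give $\chi(\N)\ge r-1+\max h_1$.

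It remains to show that $\max h_1\ge d-1$. Suppose not. Let $x$ be the label in the hypothesis. Suppose it has $m$ strands, of which $m_0$ have $h=0$ and $m_d\ge m_0$ have $h=d$. By (ii), $h-h_1\ge1$ wherever $h\ge1$. By our supposition, $h-h_1\ge2$ wherever $h=d$. So \eqref{eq:dimC} gives
\[
\dim C_x\ge m-m_0+m_d\ge m .
\]
But $C_x$ lies in the hyperplane of $K^m$ where the coordinates sum to zero, a contradiction.
\end{proof}

\subsection{The Dual System}

If Lemma \ref{lem:generic} does not apply to $\N^+$, we apply it to the dual of $\N^-$. A related duality for free group algebras is studied in \cite{SEP25}.

For $c\in\St(u)$, let $o(u,c)=1$ if $u$ is the letter of $w$ read immediately after $c$, and let $o(u,c)=-1$ otherwise. The two signs at a corner are opposite, and $o(x^{-1},cx)=-o(x,c)$. Hence, for any system $\N$, the spaces
\[
N_u^\vee=\Big\{\xi\in V_u^*:\sum_{c\in\St(u)}o(u,c)\,\xi_c(n_c)=0\text{ for all }n\in N_u\Big\}
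\]
form a system $\N^\vee$ for $W^*$.

Let $Z$ be the kernel of the sum map $\bigoplus_uN_u\to N_*$. Sending $(n_u)\in Z$ to the vector with components $o(u,c)(n_u)_c$ identifies $Z$ with the annihilator of $N^\vee_*$ in $V$. Therefore
\[
\chi(\N^\vee)=(d|w|-\dim Z)-\Big(d|w|-\sum_x\dim N_x\Big)=\sum_x\dim N_x-\dim Z=\chi(\N).
\]

If $\N$ is leafless, then $Z$ projects onto each $N_u$. An element of $N_*^\vee$ supported on $\St(u)$ annihilates $Z$, so it lies in $N_u^\vee$. Thus $\N^\vee$ is saturated. Also, $\N^\vee$ is efficient if $\N$ is full, and connected if $\N$ is connected.

Use the reversed stacking for $\N^\vee$. Then $\operatorname{gr}_s\N^\vee$ annihilates $\operatorname{gr}_s\N$. Summing dimensions over the strands with a given label shows that it is the whole annihilator. So the function $h$ of $\N^\vee$ is $d-h$.

Now fix a label $x$. If at least as many of its strands have $h=d$ as have $h=0$ for $\N^+$, apply Lemma \ref{lem:generic} to $\N^+$. Otherwise more of them have $h=0$ than have $h=d$. Since $\N^-\subseteq\N^+$, the same is true for $\N^-$. Then Lemma \ref{lem:generic} applies to the dual of $\N^-$. In either case
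\[
\chi(N)\ge d+r-2\ge d+\pi(w)-2 .
\]
This is \eqref{eq:goal}. It proves Proposition \ref{prop:dep} and Theorem \ref{thm:onerel}.

\end{document}
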